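\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\hh}{\hat{h}}

\theoremstyle{plain}
\newtheorem{propa}{Proposition}[section]
\newtheorem{lmma}[propa]{Lemma}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rqu}[thm]{Remark}

\begin{document}

\title[Lehmer's problem on degenerate abelian varieties]{Lehmer's problem on degenerate abelian varieties by a determinant argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

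\begin{abstract}
Let $A$ be a simple abelian variety of dimension $g$ over a number field. By a theorem of Masser, a non-torsion point of degree $D$ has N\'eron--Tate height at least $cD^{-2g-1-\varepsilon}$. If $A$ is totally degenerate at one finite place, we replace $2g+1$ by $2+1/g$. If it has any positive toric rank at one place, we obtain an exponent smaller than $g+1$, and smaller than $2$ for points generating a Galois extension. This extends to all dimensions the results of Hindry--Silverman and David on elliptic curves with non-integral $j$-invariant.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main result}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$. Fix an ample symmetric line bundle $L$ on $A$ and write $\hh : A(\overline{K})\to\R$ for the associated N\'eron--Tate height. The degree of a point $P\in A(\overline{K})$ is $[K(P):K]$. The word ``simple'' always means simple over $\overline{K}$.

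The toric rank of $A$ at a finite place $v$ is the dimension of the toric part of its reduction above $v$, over any finite extension where this reduction is semistable. It vanishes exactly when $A$ has potential good reduction at $v$. When it equals $g$, we call $A$ totally degenerate at $v$. The modular Jacobians $J_0(p)$ and the Jacobians of Mumford curves are examples.

This paper concerns the abelian version of Lehmer's problem, see \cite{DH}.

\begin{conj}\label{conj}
If $A$ is simple, then there is $c>0$ such that $\hh(P)\geq cD^{-1/g}$ for every non-torsion point $P$ of degree $D$.
\end{conj}

We say that $A$ admits the exponent $\kappa$ if, for each $\varepsilon>0$, there is $c_\varepsilon>0$ such that $\hh(P)\geq c_\varepsilon D^{-\kappa-\varepsilon}$ for every non-torsion point $P$ of degree $D$. The following exponents are known:
\begin{itemize}
\item (Masser) $2g+1$ for every $A$, see \cite{Ma2}, which refines \cite{Ma1};
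\item (Laurent, David--Hindry) $1/g$ if $A$ is simple with complex multiplication \cite{La,DH};
\item (Hindry--Silverman, David) $2$, then $15/8$, if $A$ is an elliptic curve with non-integral $j$-invariant \cite{HS,Da}.
\end{itemize}

The last item shows that one place of bad reduction helps when $g=1$. Looper and Silverman \cite{LS} took up the problem of carrying this over to higher dimension. They treated abelian surfaces over function fields, for the so-called Bernoulli part of the height. Over number fields and without complex multiplication, the exponents that we know of in the literature all grow linearly with $g$.

Our main result treats every dimension and every toric rank.

\begin{thm}\label{thm main}
Let $A$ be simple, with toric rank $r\geq 1$ at some finite place. Then $A$ admits the exponent
\[
\kappa(g,r)=\min\left\{\frac{(2g+1)(2g-r)}{gr},\ \frac{4g+2}{r+2},\ \frac{(2g+1)(2g+3)}{4g+4}\right\}.
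\]
In particular, $\kappa(g,r)<g+1$ and $\kappa(g,g)\leq 2+1/g$.
\end{thm}

In the totally degenerate case, the dimension therefore disappears from the exponent.

\begin{cor}\label{cor}
Every abelian variety which is totally degenerate at some finite place, simple or not, admits the exponent $5/2$.
\end{cor}

The same method gives two further bounds. The first one does not involve the degree. The second one has an exponent below $2$ as soon as $r\geq1$.

\begin{thm}\label{thm second}
Let $A$ be simple, with toric rank $r\geq 1$ at a finite place $v$, and let $\varepsilon>0$. There are $c,c_\varepsilon>0$ such that every non-torsion point $P$ has the following properties.
\begin{enumerate}[(i)]
\item If all ramification indices of $K(P)/K$ above $v$ are at most $e$, then
\[
\hh(P)\geq c\,e^{-(4g+2)/r}(\log 2e)^{-2g}.
\]
\item If $K(P)/K$ is Galois of degree $D$, then $\hh(P)\geq c_\varepsilon D^{-2+r/g-\varepsilon}$.
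\end{enumerate}
\end{thm}

\begin{rqu}
$a)$ We do not reach the exponent $1/g$, and Conjecture \ref{conj} remains open for these varieties. By Theorem \ref{thm second} $(i)$, its inequality does hold for the points whose ramification indices above $v$ are at most $D^{\theta}$, for any fixed $\theta<r/(4g^2+2g)$.

$b)$ We have $\kappa(1,1)=15/8$, which is David's exponent. So Theorem \ref{thm main} is new only for $g\geq 2$. The term $(4g+2)/(r+2)$ takes Masser's value at $r=0$ and the value of Hindry and Silverman at $g=r=1$.

$c)$ A height gap under bounded ramification is due to Baker \cite{Ba} for elliptic curves, with explicit bounds by Pottmeyer \cite{Po}, and to Gubler \cite{Gu1} for totally degenerate abelian varieties. The point of Theorem \ref{thm second} $(i)$ is the polynomial dependence on $e$ in every dimension.

$d)$ For $g=1$, Galateau and Mah\'e \cite{GM} proved Theorem \ref{thm second} $(ii)$ without $\varepsilon$ and without any assumption on the reduction.
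\end{rqu}

\subsection{Sketch of the proof of Theorem \ref{thm main}}
The uniformization of $A$ at $v$ provides a homomorphism $\tau$ from $A(\overline{K})$ to a real torus of dimension $r$. It has two features. The image of a point with ramification index $e$ has order $O(e)$, and points which are conjugate over $K_v$ have the same image. Both are classical tools on Tate curves \cite{HS,Ba}, and the second one is combined with equidistribution in \cite{Pl}.

$\mathbf{Step\;1}$ (Proposition \ref{prop det}): Consider a set of about $N$ points in general position. If its image under $\tau$ has substantially fewer than $N^{r/2g}$ elements, then an interpolation determinant is very small at $v$. The product formula then bounds the heights from below. Determinants in bases of the kind we use were applied to Lehmer's problem by Looper \cite{Lo}.

$\mathbf{Step\;2}$ (Propositions \ref{prop small} and \ref{prop one}): If the ramification of $P$ is small, we apply Step 1 to the multiples of $P$. Only $O(e)$ of them have distinct images, and this gives Theorem \ref{thm second} $(i)$.

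$\mathbf{Step\;3}$ (Proposition \ref{prop large}): If the ramification is large, then the conjugates of $P$ have few images. They need not be in general position, but suitable dilates of them are (Lemma \ref{lmm zero2}). This zero estimate adapts techniques of Dobrowolski \cite{Do}, Amoroso--David \cite{AD} and David--Hindry \cite{DH}.

\section{Preliminaries}
Until the proof of Corollary \ref{cor}, the variety $A$ is simple, with toric rank $r\geq1$ at $v$. A finite extension of $K$ increases neither degrees nor ramification indices, and it preserves the Galois condition. So we may assume that $A$ has split semistable reduction at $v$. Replacing $L$ by a power only rescales $\hh$. So we may also assume that $L=L_0^{4g+1}$, where $L_0$ is very ample, symmetric and rigidified at the origin.

The letters $c,c_0,c_1,\dots$ denote positive constants depending only on $K$, $A$, $L$ and $v$. The value of $c$ may change from line to line.

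\subsection{Heights and sections}
For each place $w$ of $K$, let $\C_w$ be the completion of $\overline{K_w}$ and fix a $K$-embedding $\overline{K}\to\C_w$. The absolute value of $\C_w$ extends a usual absolute value of $\Q$. Put $n_w=[K_w:\Q_w]/[K:\Q]$.

We endow $L$ and its powers with their canonical metrics $\Vert\cdot\Vert_w$, see \cite[Section 9.5]{BG}. The isomorphism $[2]^*L\simeq L^4$ is an isometry, and for all but finitely many $w$ the metric comes from a fixed model of $(A,L)$. Let $F/K$ be finite and Galois with group $G$. If $x\in A(F)$ and if $\xi\neq0$ is an $F$-rational vector in the fibre of $L^d$ at $x$, then
\begin{equation}\label{eq height}
d\,\hh(x)=-\sum_w \frac{n_w}{\#G}\sum_{\sigma\in G}\log\Vert\sigma\xi\Vert_w .
\end{equation}
For a global section $s$, we write $\Vert s\Vert_w$ for the supremum of $\Vert s(x)\Vert_w$ over $A(\C_w)$.

An integer is called admissible if it has the form $1+4+\dots+4^k$ with $k\geq0$. For every real $t\geq1$, each of the intervals $[t/5,t]$ and $[t,5t]$ contains an admissible integer.

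\begin{lmm}\label{lmm basis}
There are reals $C_w\geq1$, all but finitely many equal to $1$, with the following property. If $d=1+4+\dots+4^k$, then $H^0(A,L^d)$ has a $K$-basis all of whose elements satisfy $\Vert s\Vert_w\leq C_w^{k+1}$ for all $w$.
\end{lmm}

\begin{proof}
Put $\mathcal{F}=[2]_*L$. For $1\leq i\leq g$, we have
\[
H^i(A,\mathcal{F}\otimes L_0^{-i})=H^i(A,L_0^{4g+1-4i})=0,
\]
because ample line bundles on $A$ have no higher cohomology. So $\mathcal{F}$ is $0$-regular with respect to $L_0$. By Mumford's theorem \cite[Theorem 1.8.5]{Laz}, the map $H^0(\mathcal{F})\otimes H^0(L^m)\to H^0(\mathcal{F}\otimes L^m)$ is onto for all $m\geq1$. By the projection formula, this says that
\[
H^0(L^{1+4m})=H^0(L)\cdot[2]^*H^0(L^m).
\]
Fix a basis $(t_i)$ of $H^0(L)$. By induction, the products $t_{i_0}\cdot[2]^*t_{i_1}\cdots[2^k]^*t_{i_k}$ span $H^0(L^d)$. Extract a basis from them and take $C_w=\max\{1,\max_i\Vert t_i\Vert_w\}$.
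\end{proof}

\subsection{Uniformization}
The next lemma collects what we need from Raynaud's theory.

\begin{lmm}\label{lmm unif}
There are a Euclidean space $V$ of dimension $r$, lattices $\Lambda\subset\Lambda'$ of $V$, a vector $y_0\in V$, an integer $c_0\geq1$ and a homomorphism $\tau:A(\C_v)\to V/\Lambda$ such that:
\begin{enumerate}[(i)]
\item $\tau(\sigma x)=\tau(x)$ for all $x\in A(\overline{K_v})$ and $\sigma\in\Gal(\overline{K_v}/K_v)$;
\item $c_0e\,\tau(x)=0$ if $K_v(x)/K_v$ is finite with ramification index $e$;
\item for each $d\geq1$, there is a decomposition
\[
H^0(A_{\C_v},L^d)=\bigoplus_{y\in\Gamma_d}W_y,\qquad \Gamma_d=(y_0+d^{-1}\Lambda')/\Lambda,
\]
into subspaces of the same dimension. If $s=\sum_y s_y$ with $s_y\in W_y$, then
\[
\Vert s_y(x)\Vert_v\leq\Vert s\Vert_v\exp\left(-\tfrac d2\,\dist(\tau(x),y)^2\right)\quad\text{for all }x\in A(\C_v).
\]
\end{enumerate}
\end{lmm}

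\begin{proof}
We recall the standard facts involved. We refer to \cite{BL,FRSS} for uniformization and theta functions, and to \cite[Section 4]{Gu2} and \cite{We} for the canonical metric.

We have $A^{\mathrm{an}}=E^{\mathrm{an}}/M'$. Here $q:E\to B$ is an extension of an abelian variety with good reduction by a split torus with character group $M\simeq\Z^r$, and $M'\subset E(K_v)$ is a lattice. Moreover, $A(F)=E(F)/M'$ for each finite extension $F/K_v$. Every $u\in M$ defines by push-out a translation-invariant line bundle $E_u$ on $B$, together with a trivialization $e_u$ of $q^*E_u$. Line bundles on $B$ carry their model metrics. The formula $\langle u,\trop(x)\rangle=-\log\Vert e_u(x)\Vert$ defines a homomorphism
\[
\trop:E(\C_v)\to V=\Hom(M,\R).
\]
It has dense image, it is Galois invariant, and it maps $M'$ onto a lattice $\Lambda$ of $V$. Let $\tau$ be the induced map. This gives $(i)$. Let $\pi$ be a uniformizer of $K_v$ and put $N=\Hom(M,\Z\log|\pi|_v)$. If $F/K_v$ has ramification index $e$, then $\trop(E(F))\subset e^{-1}N$. So $(ii)$ holds with $c_0=[N:\Lambda]$.

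The pull-back of $L$ to $E^{\mathrm{an}}$ is $q^*H$ for some ample line bundle $H$ on $B$. The polarization defines a scalar product on $V$, which identifies $M$ with a lattice $\Lambda'\supset\Lambda$. The canonical metric of $L$ pulls back to a constant multiple of the metric of $q^*H$ times $\exp(-\frac12|\trop(x)-y_0|^2)$, for some $y_0\in V$.

A section $s$ of $L^d$ pulls back to a theta function, which has a Fourier expansion $\sum_{u\in\Lambda'}a_ue_u$ with $a_u\in H^0(B,H^d\otimes E_u^{-1})$. In each class of $\Lambda'/d\Lambda$, one coefficient can be chosen freely, and it determines the others in that class. Put $y_u=y_0-u/d$. For $y\in\Gamma_d$, let $W_y$ consist of the series supported on those $u$ for which $y_u$ maps to $y$. This space has dimension $h^0(B,H^d)$, and $H^0(L^d)$ is the direct sum of the $W_y$.

Completing the square, we find that the canonical norm of the term $a_ue_u$ at $x$ equals
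\[
b_u\Vert a_u(q(x))\Vert\exp\left(-\tfrac d2|\trop(x)-y_u|^2\right),
\]
where $b_u>0$ does not depend on $x$. On each non-empty fibre of $\trop$, the supremum norm of a Fourier series is the maximum of the supremum norms of its terms. Letting this fibre tend to $y_u$, we get $b_u\sup_B\Vert a_u\Vert\leq\Vert s\Vert_v$. The bound in $(iii)$ now follows from the ultrametric inequality.
\end{proof}

\subsection{Degrees}
Let $W\subset A$ be an equidimensional closed subset. We write $\deg W$ for the sum of the degrees of its geometric components with respect to $L$. For a real $d\geq1$, put
\[
\omega_d(W)=d^{\dim W}\deg W .
\]
Since $[p]$ is \'etale and $[p]^*L\simeq L^{p^2}$, we have
\begin{equation}\label{eq pullback}
\deg[p]^{-1}W=p^{2(g-\dim W)}\deg W.
\end{equation}
The first lemma is a usual form of B\'ezout's theorem, compare \cite{Ph}.

\begin{lmm}\label{lmm bezout}
Let $Y$ be the intersection of $W$ with a family of effective divisors, each numerically equivalent to $L^{d'}$ for some $d'\leq d$. Then $\sum_Z\omega_d(Z)\leq\omega_d(W)$, where $Z$ runs over the geometric components of $Y$.
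\end{lmm}

\begin{proof}
Start with the list of geometric components of $W$. If a member $Z$ of the list is not contained in $Y$, choose a divisor of the family which does not contain $Z$, and replace $Z$ by the components of its intersection with this divisor. This does not increase the sum of the $\omega_d$. The process stops with a list of irreducible varieties whose union is $Y$, and every component of $Y$ occurs in it.
\end{proof}

As $A$ is simple, the stabilizer $\Stab(Z)=\{x : Z+x=Z\}$ of an irreducible subvariety $Z\subsetneq A_{\overline{K}}$ is finite. The second lemma is a variant of a lemma of Dobrowolski \cite{Do}, see also \cite{DH}.

\begin{lmm}\label{lmm good}
Let $W\subsetneq A$ be closed and irreducible over $K$. Then
\[
\deg[p]W=p^{2\dim W}\deg W
\]
for all primes $p$, with at most $(g+1)\log_2\deg W$ exceptions.
\end{lmm}

\begin{proof}
Let $Z$ be a geometric component of $W$, and put $k=\dim Z<g$. We have $\Stab(Z)=\bigcap_{x\in Z}(Z-x)$. Since this group is finite, the intersection of $k+1$ general translates $Z-x$ is already finite. B\'ezout's theorem gives $\#\Stab(Z)\leq(\deg W)^g$. Hence at most $g\log_2\deg W$ primes divide $\#\Stab(Z)$. For any other prime $p$, the map $Z\to[p]Z$ is birational, and so $\deg[p]Z=p^{2k}\deg Z$.

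Let $G_n$ be the stabilizer of $[n]Z$ in $\Gal(\overline{K}/K)$. It consists of the $\sigma$ such that $\sigma Z=Z+T$ for some $T\in A[n]$. Suppose that $p\nmid n$ and $\sigma\in G_p\cap G_n$, say $\sigma Z=Z+T=Z+T'$ with $T\in A[p]$ and $T'\in A[n]$. Then $T-T'\in\Stab(Z)$, and $T$ is a multiple of $T-T'$. Thus $\sigma\in G_1$.

Consequently, if $p_1,\dots,p_t$ are distinct primes with $G_{p_i}\neq G_1$, then
\[
G_1\subsetneq G_{p_1}\subsetneq G_{p_1p_2}\subsetneq\dots\subsetneq G_{p_1\cdots p_t}.
\]
The index of $G_1$ is at most $\deg W$, whence $t\leq\log_2\deg W$. Finally, if $G_p=G_1$, then distinct geometric components of $W$ have distinct images under $[p]$. The lemma follows.
\end{proof}

\section{A determinant argument}
Put $n=\dim H^0(A,L^d)$. Given sections $s_1,\dots,s_n$ of $L^d$ and points $x_1,\dots,x_n$, we view $\det(s_i(x_j))$ as a vector in the tensor product of the fibres of $L^d$ at the $x_j$. Balls in $V/\Lambda$ are closed.

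\begin{lmma}\label{lmm local}
There is $c_1\in(0,1]$ with the following property. Let $T\geq1$ and $\rho\geq1/d$ satisfy $T\rho^r\leq c_1$. Let $Y\subset V/\Lambda$ be covered by at most $T$ balls of radius $\rho$. Take $x_1,\dots,x_n\in A(\C_v)$, and let $n'$ be the number of $j$ with $\tau(x_j)\in Y$. Then, for all $s_1,\dots,s_n\in H^0(A_{\C_v},L^d)$,
\[
\Vert\det(s_i(x_j))\Vert_v\leq\exp\left(-\frac{d\rho^2}{2}\Big(n'-\frac n4\Big)\right)\prod_{i=1}^n\Vert s_i\Vert_v .
\]
\end{lmma}

\begin{proof}
The set $\Gamma_d$ has $d^r[\Lambda':\Lambda]$ elements. As $d\rho\geq1$, a ball of radius $2\rho$ contains at most $c(d\rho)^r$ of them. So, if $c_1$ is small enough, at most a quarter of the elements of $\Gamma_d$ lie within distance $\rho$ of $Y$. Let $W'$ be the sum of the corresponding spaces $W_y$, and let $W''$ be the sum of the others. Then $\dim W'\leq n/4$.

Write $s_i=s_i'+s_i''$ accordingly. By Lemma \ref{lmm unif} $(iii)$, both summands have norm at most $\Vert s_i\Vert_v$, and
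\[
\Vert s_i''(x)\Vert_v\leq\exp(-d\rho^2/2)\Vert s_i\Vert_v\quad\text{if }\tau(x)\in Y.
\]
Expand the determinant by multilinearity in the rows. A term with more than $n/4$ rows from $W'$ vanishes. Expand each remaining term as a sum over permutations. In every resulting product, at least $n'-n/4$ factors have the form $s_i''(x_j)$ with $\tau(x_j)\in Y$. We conclude by the ultrametric inequality.
\end{proof}

A set $\Omega\subset A(\overline{K})$ is called $d$-determining if no non-zero section of $L^d$ over $\overline{K}$ vanishes on it. Here is the global form of the previous lemma.

\begin{propa}\label{prop det}
There are $c_2>0$ and $c_3\geq2$ with the following property. Let $T\geq1$, $\rho>0$ and $0<\gamma\leq1$. Let $F/K$ be finite and Galois with group $G$, and let $\Omega\subset A(F)$ be a finite set. Assume that:
\begin{enumerate}[(i)]
\item $T\rho^r\leq c_1$;
\item $\Omega$ is $d$-determining for an admissible integer $d\geq c_3(\gamma\rho^2)^{-1}\log\big(2/(\gamma\rho^2)\big)$;
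\item there are a subset $G'\subset G$ with $\#G'\geq\gamma\#G$ and sets $Y_\sigma\subset V/\Lambda$ for $\sigma\in G'$, each covered by at most $T$ balls of radius $\rho$, such that every $x\in\Omega$ satisfies $\tau(\sigma x)\in Y_\sigma$ for at least half of the $\sigma\in G'$.
\end{enumerate}
Then $\max_{x\in\Omega}\hh(x)\geq c_2\gamma\rho^2$.
\end{propa}

\begin{proof}
By $(i)$ we have $\rho\leq1$, and then $(ii)$ gives $d\rho\geq1$. Write $d=1+\dots+4^k$ and take the basis $s_1,\dots,s_n$ of Lemma \ref{lmm basis}. As $\Omega$ is $d$-determining, we can find $x_1,\dots,x_n\in\Omega$ such that $\Delta=\det(s_i(x_j))$ is non-zero. The sections being defined over $K$, we have $\sigma\Delta=\det(s_i(\sigma x_j))$ for all $\sigma\in G$.

For all $w$ and $\sigma$, we have $\Vert\sigma\Delta\Vert_w\leq C_w^{n(k+1)}$, with an extra factor $n!$ if $w$ is archimedean. For $\sigma\in G'$, let $n_\sigma$ be the number of $j$ with $\tau(\sigma x_j)\in Y_\sigma$. Lemma \ref{lmm local} improves the bound at $v$ by the factor $\exp(-\frac12d\rho^2(n_\sigma-n/4))$. By $(iii)$,
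\[
\sum_{\sigma\in G'}\Big(n_\sigma-\frac n4\Big)\geq\frac n4\#G'\geq\frac{\gamma n}{4}\#G .
\]
Formula \eqref{eq height}, applied to the tensor product of the fibres, therefore yields
\[
d\sum_{j=1}^n\hh(x_j)\geq\frac{n_v}{8}\gamma\rho^2dn-\log n!-n(k+1)\sum_wn_w\log C_w .
\]
Since $n\leq cd^g$ and $4^k\leq d$, dividing by $dn$ gives
\[
\max_{x\in\Omega}\hh(x)\geq\frac{n_v}{8}\gamma\rho^2-c\,\frac{\log 2d}{d}.
\]
If $c_3$ is large enough, then $(ii)$ makes the last term at most $n_v\gamma\rho^2/16$.
\end{proof}

\section{Two zero estimates}
We now produce determining sets. For $S\subset\Z$, let $S(j)$ be the set of sums of $j$ elements of $S$, with $S(0)=\{0\}$. The first estimate is a special case of Philippon's \cite{Ph}, and we include its short proof.

\begin{lmma}\label{lmm zero1}
Let $P$ be a non-torsion point. Let $S\subset\Z$ be a finite set containing $0$, with $\#S>d^g\deg A$. Then $\{[k]P : k\in S(g)\}$ is $d$-determining.
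\end{lmma}

\begin{proof}
Suppose that a non-zero section $s$ of $L^d$ vanishes on this set. Let $Y_j$ be the set of $x$ such that $s(x+[k]P)=0$ for all $k\in S(j)$. Then $A\supsetneq Y_0\supset\dots\supset Y_g$, and $Y_g$ contains the origin. So $\dim Y_j=\dim Y_{j+1}$ for some $j<g$.

Let $Z$ be a geometric component of $Y_{j+1}$ of this dimension. The translates $Z+[k]P$ with $k\in S$ are components of $Y_j$. They are pairwise distinct since $\Stab(Z)$ is finite and $P$ is not torsion. Lemma \ref{lmm bezout} gives $\#S\leq d^g\deg A$, a contradiction.
\end{proof}

The second estimate takes all conjugates of a point into account.

\begin{lmma}\label{lmm zero2}
Let $P$ be a point of degree $D$. Let $d,m\geq1$ be integers and let $b\geq2$ be a real with $db^{2m}\geq D$. Let $\mathcal{P}$ be a set of primes in $[b/2,b]$. Assume that
\[
\#\mathcal{P}>(g+1)\log_2\big((db^{2m})^g\deg A\big)\quad\text{and}\quad d^g\deg A<4^{-gm}b^{-2g(g-1)}D.
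\]
Then the set of points $[p_1\cdots p_m]\sigma P$, with $p_i\in\mathcal{P}$ and $\sigma\in\Gal(\overline{K}/K)$, is $d$-determining.
\end{lmma}

\begin{proof}
Suppose not. As our set is Galois stable, a non-zero section $s$ of $L^d$ defined over $K$ vanishes on it. For $0\leq j\leq m$, put $d_j=db^{2(m-j)}$ and
\[
Y_j=\{x\in A : s([p_{j+1}\cdots p_m]x)=0\text{ for all }p_{j+1},\dots,p_m\in\mathcal{P}\}.
\]
This is a proper closed subset defined over $K$. It is cut out by divisors numerically equivalent to powers $L^{d'}$ with $d'\leq d_j$. Moreover, $P\in Y_0$, and $[p]Y_j\subset Y_{j+1}$ for all $p\in\mathcal{P}$.

We construct $K$-irreducible components $W_j$ of $Y_j$. Let $W_0$ be one containing $P$. If $\dim W_0=0$, then $\deg W_0=D$. Otherwise $\omega_{d_0}(W_0)\geq d_0\geq D$. In both cases,
\begin{equation}\label{eq start}
\omega_{d_0}(W_0)\geq D.
\end{equation}
Suppose that $W_j$ is constructed, with $j<m$. Lemma \ref{lmm bezout} gives $\deg W_j\leq d_0^g\deg A$. So Lemma \ref{lmm good} provides $p\in\mathcal{P}$ such that $\deg[p]W_j=p^{2\dim W_j}\deg W_j$. Let $W_{j+1}$ be a $K$-irreducible component of $Y_{j+1}$ containing $[p]W_j$, and let $k$ be its dimension.

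\underline{Case $k=\dim W_j$:} Then $W_{j+1}=[p]W_j$. As $p\geq b/2$, we get
\[
\omega_{d_{j+1}}(W_{j+1})=(p^2d_{j+1})^k\deg W_j\geq4^{-g}\omega_{d_j}(W_j).
\]

\underline{Case $k>\dim W_j$:} The geometric components of $W_j$ are components of $Y_j$ contained in $[p]^{-1}W_{j+1}$. They are therefore components of $Y_j\cap[p]^{-1}W_{j+1}$. Lemma \ref{lmm bezout} and \eqref{eq pullback} give
\[
\omega_{d_j}(W_j)\leq d_j^k\,p^{2(g-k)}\deg W_{j+1}\leq b^{2g}\omega_{d_{j+1}}(W_{j+1}).
\]

The second case occurs at most $g-1$ times. Combining these inequalities with \eqref{eq start} and Lemma \ref{lmm bezout}, we obtain
\[
d^g\deg A\geq\omega_d(W_m)\geq4^{-gm}b^{-2g(g-1)}D,
\]
against our assumption.
\end{proof}

\section{Proofs of Theorems \ref{thm main} and \ref{thm second}}
In this section, $P$ is a non-torsion point of degree $D$, and $G$ is the Galois group of the normal closure of $K(P)/K$. For $\sigma\in G$, let $e_\sigma$ be the ramification index of $K_v(\sigma P)/K_v$. The $e_\sigma$ are the ramification indices of $K(P)/K$ above $v$. Lemma \ref{lmm unif} yields two facts:
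\begin{enumerate}[(a)]
\item $\tau(\sigma P)$ is killed by $c_0e_\sigma$;
\item at least $e_\sigma$ conjugates of $P$ have the same image under $\tau$ as $\sigma P$, namely its conjugates over $K_v$.
\end{enumerate}

We begin with small ramification.

\begin{propa}\label{prop small}
Let $e\geq1$ be a real such that $e_\sigma\leq e$ for at least half of the $\sigma\in G$. Then $\hh(P)\geq c\,e^{-(4g+2)/r}(\log2e)^{-2g}$.
\end{propa}

\begin{proof}
Let $G'$ be the set of these $\sigma$. For $\sigma\in G'$, let $Y_\sigma$ be the group generated by $\tau(\sigma P)$. By (a), it has at most $T=c_0e$ elements. Put $\gamma=1/2$ and $\rho=(c_1/T)^{1/r}$. The inequality in Proposition \ref{prop det} $(ii)$ holds for some admissible $d\leq c\,e^{2/r}\log2e$.

Put $N=d^g\deg A$. By Lemma \ref{lmm zero1}, the set $\Omega=\{[k]P : 0\leq k\leq gN\}$ is $d$-determining. We have $\tau(\sigma\Omega)\subset Y_\sigma$ for all $\sigma\in G'$. Proposition \ref{prop det} gives $(gN)^2\hh(P)\geq c\,e^{-2/r}$, which is the desired bound.
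\end{proof}

Next, we use a single value of $\tau$ shared by many conjugates.

\begin{propa}\label{prop one}
Let $F/K$ be finite and Galois, and let $Q\in A(F)$ be a non-torsion point. Assume that $\tau(\sigma Q)$ takes one value $y$ for a proportion at least $\gamma>0$ of the $\sigma\in\Gal(F/K)$. Then $\hh(Q)\geq c\,\gamma^{2g+1}(\log(2/\gamma))^{-2g}$.
\end{propa}

\begin{proof}
Put $T=1$ and $\rho=c_1^{1/r}$. The inequality in Proposition \ref{prop det} $(ii)$ holds for some admissible $d\leq c\,\gamma^{-1}\log(2/\gamma)$. Cover $V/\Lambda$ by $c_4$ sets of diameter at most $\rho/g$, and put $N=c_4d^g\deg A$.

One of these sets contains $ky$ for more than $d^g\deg A$ integers $k\in[0,N]$. Subtracting one such integer from all of them, we get a set $S\subset[-N,N]$ containing $0$, with $\#S>d^g\deg A$ and $\dist(ky,0)\leq\rho/g$ for all $k\in S$. By Lemma \ref{lmm zero1}, the set $\Omega=\{[k]Q : k\in S(g)\}$ is $d$-determining. If $\tau(\sigma Q)=y$, then $\tau(\sigma\Omega)$ lies in the ball of radius $\rho$ about $0$. Proposition \ref{prop det} gives $(gN)^2\hh(Q)\geq c\gamma$.
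\end{proof}

It remains to treat large ramification. This is where all conjugates of $P$ enter the same determinant.

\begin{propa}\label{prop large}
Let $0<\varepsilon<1$. If $e_\sigma\geq D^{1-r/2g+\varepsilon}$ for at least half of the $\sigma\in G$, then $\hh(P)\geq c_\varepsilon D^{-1-\varepsilon}$, where $c_\varepsilon>0$ does not depend on $P$.
\end{propa}

\begin{proof}
By Northcott's theorem, we may assume that $D$ is large in terms of $\varepsilon$ and the fixed data. Put $\delta=\varepsilon/4g^2$ and $b=D^\delta$. Choose an admissible $d$ with
\[
\tfrac15D^{1/g-2g\delta}\leq d\leq D^{1/g-2g\delta}.
\]
Let $m$ be the least positive integer such that $db^{2m}\geq D$. Then
\begin{equation}\label{eq m}
m\leq1/\delta\quad\text{and}\quad db^{2m}\leq b^2D\leq D^2 .
\end{equation}
Take a set $\mathcal{P}$ of $\lceil(\log D)^2\rceil$ primes in $[b/2,b]$, and let $\mathcal{K}$ be the set of products $p_1\cdots p_m$ with $p_i\in\mathcal{P}$. For large $D$, such a set $\mathcal{P}$ exists and $\#\mathcal{K}\leq D^\delta$. Since $d^g\leq b^{-2g^2}D$, the bounds \eqref{eq m} show that both assumptions of Lemma \ref{lmm zero2} hold. Hence
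\[
\Omega=\{[k]\sigma P : k\in\mathcal{K},\ \sigma\in G\}
\]
is $d$-determining.

Let $Y$ be the set of all $k\tau(\sigma P)$ with $k\in\mathcal{K}$ and $e_\sigma\geq D^{1-r/2g+\varepsilon}$. By (b), these $\sigma$ give at most $D^{r/2g-\varepsilon}$ values $\tau(\sigma P)$. Thus $Y$ is non-empty and has at most $T=D^{r/2g-\varepsilon+\delta}$ elements. By assumption, every $x\in\Omega$ satisfies $\tau(\sigma x)\in Y$ for at least half of the $\sigma\in G$.

We apply Proposition \ref{prop det} with $G'=G$, $Y_\sigma=Y$, $\gamma=1$ and $\rho^2=D^\delta/d$. As $r\leq g$, we have
\[
T\rho^r\leq5^{r/2}D^{-\varepsilon+\delta+r(2g+1)\delta/2}\leq5^{r/2}D^{-\varepsilon/4},
\]
so that $(i)$ holds for large $D$. The inequality in $(ii)$ reads $D^\delta\geq c_3\log(2d/D^\delta)$, which also holds for large $D$. We conclude that $b^{2m}\hh(P)\geq c_2D^\delta/d$. Together with \eqref{eq m}, this gives $\hh(P)\geq c_2D^{-1-\delta}$.
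\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
We obtain the three exponents one after the other. Powers of $\log 2D$ are absorbed by $D^\varepsilon$. Note first that if $e_\sigma>E$ for some $\sigma$, then (b) and Proposition \ref{prop one} with $Q=P$ give
\begin{equation}\label{eq big}
\hh(P)\geq c\,(E/D)^{2g+1}(\log2D)^{-2g}\qquad(E\geq1).
\end{equation}

\underline{First exponent:} Let $0<\varepsilon<1$ and put $E=D^{1-r/2g+\varepsilon}$. If $e_\sigma\leq E$ for at least half of the $\sigma$, then Proposition \ref{prop small} gives the exponent
\[
\frac{4g+2}{r}\Big(1-\frac{r}{2g}+\varepsilon\Big)=\frac{(2g+1)(2g-r)}{gr}+\frac{4g+2}{r}\,\varepsilon .
\]
Otherwise, Proposition \ref{prop large} gives the exponent $1+\varepsilon$, which is smaller. As $\varepsilon$ is arbitrary, we are done.

\underline{Second exponent:} Put $E=D^{r/(r+2)}$. If $e_\sigma\leq E$ for all $\sigma$, we use Proposition \ref{prop small}. Otherwise, we use \eqref{eq big}. Both give the exponent $(4g+2)/(r+2)$.

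\underline{Third exponent:} Put $E=D^{(2g+1)/(4g+4)}$. If $e_\sigma>E$ for some $\sigma$, then \eqref{eq big} gives the exponent $(2g+1)(2g+3)/(4g+4)$. Otherwise, some integer $e\leq E$ equals $e_\sigma$ for a proportion at least $1/E$ of the $\sigma$. By (a), the point $Q=[c_0e]P$ satisfies $\tau(\sigma Q)=0$ for these $\sigma$. Proposition \ref{prop one} then yields
\[
\hh(P)=(c_0e)^{-2}\hh(Q)\geq c\,E^{-2g-3}(\log2D)^{-2g},
\]
which is the same exponent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm second}]
Item $(i)$ follows from Proposition \ref{prop small}. For $(ii)$, all the $e_\sigma$ are equal to one integer $e$, and we may assume that $\varepsilon<1$. If $e\geq D^{1-r/2g+\varepsilon/2}$, we apply Proposition \ref{prop large} and use $2-r/g\geq1$. If not, we apply Proposition \ref{prop one} to $Q=[c_0e]P$ with $y=0$ and $\gamma=1$. We get $\hh(P)\geq c\,e^{-2}\geq cD^{-2+r/g-\varepsilon}$.
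\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
After a finite extension of $K$, there is an isogeny $(f_1,\dots,f_t):A\to A_1\times\dots\times A_t$ with simple factors. Each $A_i$ is totally degenerate at a place above the given one. A non-torsion point $P$ of degree $D$ has a non-torsion image $f_i(P)$, of degree at most $D$. As $L$ is ample, $\hh(P)\geq c\,\hh_{A_i}(f_i(P))$. It remains to apply Theorem \ref{thm main} to $A_i$, and to note that $\kappa(1,1)=15/8$ and $\kappa(g,g)\leq5/2$ for $g\geq2$.
\end{proof}

\end{document}
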